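\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Fact}[thm]{Fact}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Prox}{\operatorname{Prox}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\argmin}{\operatornamewithlimits{argmin}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\jj}{\mathfrak{q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Cloc}{\mathcal{C}^{1,1}_{\mathrm{loc}}}
\newcommand{\FF}{\mathcal{F}}
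\newcommand{\MM}{\mathcal{M}}
\newcommand{\vphi}{\varphi^{\alpha}_{\mu}}
\newcommand{\RX}{\left]-\infty,+\infty\right]}
\newcommand{\RP}{\left]0,+\infty\right[}

\title{A proximal approach to $\CC^2$ approximation and $\CC^2$ extension in Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Whitney's approximation and extension theorems both hold at order two in separable Hilbert space. Every real-valued $\CC^2$ function on an open set can be approximated by real analytic functions, together with its first two derivatives, in the fine topology. Every Whitney field of order two on a closed set comes from a $\CC^2$ function. The approximation theorem of Moulis (1971) needs a third derivative to control the second, and Wells (1973) showed that the extension theorem fails at order three. Both of our results rest on Moreau envelopes, which allow a function with Lipschitz gradient to be smoothed with no increase in the Lipschitz constant. Applications to proximal mappings and to the proximal average are given.
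\end{abstract}

\section{Introduction}

Moreau envelopes regularize functions with constants that do not depend on the dimension. The standard example is the Lasry--Lions envelope \cite{LL}. It is a special case of the proximal average of Chen, Wang and Planiden \cite{CWP}, which has a Lipschitz gradient as soon as one of the averaged functions is proximal and has one. These constructions stop at the class $\CC^{1,1}$. In $\R^n$ this does no harm, since convolution then produces a $\CC^\infty$ function with the same bounds on the curvature. In infinite dimensions convolution does not produce Fr\'echet smoothness, and the Moreau envelope $\frac12\sum_i\max\{x_i,0\}^2$ on $\ell^2$ is not twice Fr\'echet differentiable at any point.

Two questions dating from the early 1970s lie in this gap.
\begin{enumerate}[label=\rm(\Alph*)]
\item\label{q:A} Can every $\CC^2$ function on an open subset of $\ell^2$ be approximated by $\CC^\infty$ functions, together with its first and second derivatives?
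\item\label{q:B} Is Whitney's extension theorem true for $\CC^2$ functions on $\ell^2$?
\end{enumerate}
We answer both affirmatively. In \ref{q:A} the approximating functions can even be real analytic, and in \ref{q:B} the extension can be real analytic off the given set, as in Whitney's theorems for $\R^n$ \cite{Wh}.

The main idea is simple. After adding a quadratic and rescaling, a function with Lipschitz gradient is the Moreau envelope of a convex function. We smooth that convex function, with no control at all on its derivatives, and then take the envelope again. The envelope remains smooth, and it restores the bound on the Hessian.

\subsection{Outline}

The rest of this section fixes notation, describes earlier results and lists our standing assumptions. Section~\ref{s:prel} gathers the tools. In Section~\ref{s:env} we smooth Moreau envelopes. Section~\ref{s:app} answers \ref{q:A} in Theorem~\ref{t:C2}, and then proves Theorem~\ref{t:main}, which also covers functions with a locally Lipschitz gradient. Section~\ref{s:ext} answers \ref{q:B} in Theorem~\ref{t:ext}. Consequences for proximal mappings and the proximal average are drawn in Section~\ref{s:prox}. Section~\ref{s:high} shows what fails at order three and what we leave open.

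\subsection{Constructs from variational and smooth analysis}

Let $H$ be a real Hilbert space, $B(a,r)$ the open ball and $\jj=\frac12\|\cdot\|^2$. The space $\Sym(H)$ of bounded self-adjoint operators carries the operator norm, and $\jj_A(x)=\frac12\scal{Ax}{x}$ for $A\in\Sym(H)$. We write $\Gamma_0(H)$ for the proper, lower semicontinuous (lsc), convex functions and $f^*$ for the Fenchel conjugate.

\begin{df}
Let $f:H\to\RX$ be proper and let $\mu>0$. The Moreau envelope and the proximal mapping of $f$ are
$$e_\mu f(x)=\inf_w\Big\{f(w)+\frac{\|w-x\|^2}{2\mu}\Big\},\qquad
\Prox_\mu f(x)=\argmin_w\Big\{f(w)+\frac{\|w-x\|^2}{2\mu}\Big\}.$$
When $e_\mu f$ and $e_\mu g$ are finite, the proximal average of \cite{CWP} with weight $\alpha\in[0,1]$ is
$\vphi=-e_\mu(-\alpha e_\mu f-(1-\alpha)e_\mu g)$.
\end{df}

All derivatives are Fr\'echet derivatives. A function is \emph{analytic} if near each point it is the sum of a uniformly convergent power series of continuous homogeneous polynomials. Restrictions to $H$ of holomorphic functions on open subsets of the complexification $H_{\mathbb C}$ are analytic, and uniform limits of holomorphic functions are holomorphic; see \cite[Chapter 1]{HJbook}.

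For a $\CC^2$ function $v$ we put
$$|v|_2(x)=|v(x)|+\|\nabla v(x)\|+\tfrac12\|\nabla^2v(x)\|.$$
The product and chain rules give $|vw|_2\le|v|_2|w|_2$ and $|\exp v|_2\le\exp|v|_2$ pointwise.

For $U\subseteq H$ open, $\Cloc(U)$ consists of the differentiable functions whose gradient is Lipschitz near each point. For such a function put
$$[u](x)=\inf_{r>0}\Lip\big(\nabla u|_{U\cap B(x,r)}\big).$$
This quantity is a seminorm in $u$ and is upper semicontinuous in $x$. It equals $\|\nabla^2u(x)\|$ when $u$ is $\CC^2$. If $\chi$ is $\CC^2$, then $\nabla(\chi u)=\chi\nabla u+u\nabla\chi$ gives
\begin{equation}\label{e:prod}
[\chi u]\le|\chi|\,[u]+2\|\nabla\chi\|\,\|\nabla u\|+\|\nabla^2\chi\|\,|u|.
\end{equation}

\subsection{Related work}

Kurzweil \cite{Ku} approximated continuous functions on $\ell^2$ by analytic ones. Moulis \cite{Mo} proved that $\CC^{2k-1}$ mappings on open subsets of $\ell^2$ can be approximated by $\CC^\infty$ mappings in the fine $\CC^k$ topology. This is the expected statement for $k=1$, but for $k=2$ it asks for three derivatives. The first-order theory was developed much further by H\'ajek and Johanis \cite{HJ} and, for analytic approximation, by Azagra, Fry and Keener \cite{AFK}; see \cite[Chapter 7]{HJbook}. Higher-order approximation is also treated by Heble \cite{He}. We use nothing from that book, and to our knowledge the later literature has continued to regard \ref{q:A} as open. On the negative side, Nemirovskii and Semenov \cite{NS} showed that uniform approximation by functions with uniformly continuous second derivative is in general impossible.

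Wells \cite{We} proved the extension theorem for $\CC^{1,1}$ functions on Hilbert space and disproved it for $\CC^3$ functions. Other proofs of his positive result are in \cite{LG,ALM}. The $\CC^1$ case is true; see \cite{AFKext,JS,JZ}. We know of no earlier answer in the remaining case \ref{q:B}.

Several ingredients below are borrowed. Smooth convex approximation in $\ell^2$ is due to Deville, Fonf and H\'ajek \cite{DFH}. Lemma~\ref{l:convex} is a variant of their result, built on the implicit smoothing of a locally finite supremum that is common in renorming theory. We prove it because we need the local form of the approximant. Gaussian smoothing of a locally finite sum goes back to \cite{Wh,Ku}, and the division argument in Theorem~\ref{t:C2} is known at order zero \cite[Chapter 7]{HJbook}. At order one, extension was deduced from Lipschitz approximation in \cite{AFKext,JS}. Our contribution is the use of the Moreau envelope to convert convex approximation into second-order estimates, and the theorems that follow from it.

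\subsection{Blanket assumptions}

From now on $H$ is separable and infinite-dimensional, and $U\subseteq H$ is nonempty and open. Functions are real-valued unless stated otherwise.

\section{Preliminaries}\label{s:prel}

We recall two classical theorems and introduce the class of smooth functions in which the construction takes place.

\subsection{Moreau envelopes of convex functions}

\begin{Fact}\emph{(\cite{Moreau}, \cite[Chapter 12 and Theorem 18.15]{BC})}\label{f:moreau}
\begin{enumerate}[label=\rm(\alph*)]
\item\label{f:m1} Let $f\in\Gamma_0(H)$ and $\lambda,\mu>0$. Then $\Prox_\mu f=(\Id+\mu\partial f)^{-1}$ is single-valued and nonexpansive on $H$. The envelope $e_\mu f$ is convex with $\mu^{-1}$-Lipschitz gradient, and $e_\lambda(e_\mu f)=e_{\lambda+\mu}f$.
\item\label{f:m2} For $F\in\Gamma_0(H)$ and $K>0$, the following are equivalent:
\begin{enumerate}[label=\rm(\roman*)]
\item $F$ is differentiable on $H$ and $\nabla F$ is $K$-Lipschitz;
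\item $F$ is differentiable on $H$ and $\nabla F-\frac K2\Id$ is $\frac K2$-Lipschitz;
\item $F^*-K^{-1}\jj$ is convex;
\item $F=e_{1/K}f$ for some $f\in\Gamma_0(H)$.
\end{enumerate}
\end{enumerate}
\end{Fact}

\subsection{Extensions with Lipschitz gradient}

\begin{Fact}\emph{(\cite{We}; see also \cite{LG,ALM})}\label{f:wells}
Let $E\subseteq H$ be nonempty, $v:E\to\R$, $p:E\to H$ and $L>0$. Suppose that for all $x,y\in E$,
\begin{equation}\label{e:wells}
v(y)\le v(x)+\tfrac12\scal{p(x)+p(y)}{y-x}+\tfrac L4\|y-x\|^2-\tfrac1{4L}\|p(y)-p(x)\|^2 .
\end{equation}
Then there is a function on $H$ with $L$-Lipschitz gradient whose values and gradients on $E$ are $v$ and $p$.
\end{Fact}

We use this in three ways.

\begin{lem}\label{l:wells}
Let $L,M>0$.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{w:a} The conclusion of Fact~\ref{f:wells} holds with $L=5M$ if, for all $x,y\in E$,
\begin{equation}\label{e:M}
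|v(y)-v(x)-\scal{p(x)}{y-x}|\le M\|y-x\|^2,\quad \|p(y)-p(x)\|\le M\|y-x\|.
\end{equation}
\item\label{w:b} If $v$ has an $L$-Lipschitz gradient on $B(a,2r)$, then $v|_{B(a,r)}$ extends to a function with $L$-Lipschitz gradient on $H$.
\item\label{w:c} Let $w\in\Cloc(H)$ satisfy $w=0$, $\nabla w=0$ and $[w]<M$ on a nonempty set $E$. Then $w$ agrees on a neighborhood of $E$ with a function whose gradient is $5M$-Lipschitz on $H$.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{w:a}: Averaging \eqref{e:M} over $(x,y)$ and $(y,x)$ gives
$$v(y)-v(x)-\tfrac12\scal{p(x)+p(y)}{y-x}\le M\|y-x\|^2.$$
Since $M\le\frac{5M}4-\frac M{20}$, inequality \eqref{e:wells} holds with $L=5M$.

\noindent\ref{w:b}: Let $p=\nabla v$ and $x,y\in B(a,r)$. The point $z=\frac{x+y}2+\frac{p(y)-p(x)}{2L}$ lies in $B(a,2r)$, so
$$v(y)+\scal{p(y)}{z-y}-\tfrac L2\|z-y\|^2\le v(z)\le v(x)+\scal{p(x)}{z-x}+\tfrac L2\|z-x\|^2 .$$
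The inequality between the outer terms is \eqref{e:wells}.

\noindent\ref{w:c}: For $a\in E$ choose $r_a>0$ so that $\nabla w$ is $M$-Lipschitz on $B(a,4r_a)$. By \ref{w:a}, it suffices to check \eqref{e:M} for $(w,\nabla w)$ on $\bigcup_{a\in E}B(a,r_a)$. Let $x\in B(a,r_a)$, $y\in B(b,r_b)$, $r=\max\{r_a,r_b\}$ and $d=\|x-y\|$. If $d<3r$, then one of the balls $B(a,4r_a)$, $B(b,4r_b)$ contains both points, and \eqref{e:M} follows. If $d\ge3r$, note that $|w|\le Mr^2/2$ and $\|\nabla w\|\le Mr$ at both points. The left sides in \eqref{e:M} are then at most $Mr^2+Mrd\le Md^2$ and $2Mr\le Md$.
\end{proof}

\subsection{Functions of finite type}

For a finite-dimensional subspace $V\subset H$ with orthogonal projection $P_V$, put
$$\pi_V:H\to V\times\R,\qquad \pi_V(x)=(P_Vx,\|x\|^2).$$

\begin{df}
A function on $U$ is locally of finite type if near each point it equals $G\circ\pi_V$, for some finite-dimensional $V$ and some $G\in\CC^\infty(V\times\R)$. These functions form the class $\FF(U)$. The class $\MM(U)$ consists of the functions that near each point are finite sums $\sum_lT_l\cdot(G_l\circ\pi_V)$, where the $T_l$ are continuous polynomials on $H$ and $G_l\in\CC^\infty(V\times\R)$.
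\end{df}

Thus $\FF(U)\subseteq\MM(U)\subseteq\CC^\infty(U)$. In a representation near $x$, the subspace $V$ may always be enlarged, and $G$ need only be smooth near $\pi_V(x)$. One may also replace $\|x\|^2$ by $\|x-P_Vx\|^2=\|x\|^2-\|P_Vx\|^2$. Both classes are closed under products and locally finite sums.

We shall need the explicit form of the usual partition of unity.

\begin{lem}\label{l:part}
Given a cover of $U$ by open subsets, there are balls $B(c_j,r_j)$, $j\ge1$, that cover $U$ and such that each $B(c_j,3r_j)$ lies in a member of the cover. Let $\theta_j\in\CC^\infty(\R,[0,1])$ equal $1$ on $]-\infty,r_j^2]$ and $0$ on $[4r_j^2,+\infty[$. Then
$$\chi_j(x)=\theta_j(\|x-c_j\|^2)\prod_{i<j}\big(1-\theta_i(\|x-c_i\|^2)\big)$$
defines a locally finite partition of unity on $U$. Moreover, $\chi_j\in\FF(H)$, $\supp\chi_j\subset B(c_j,3r_j)$ and $\sup_H|\chi_j|_2<\infty$.
\end{lem}

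\begin{proof}
The balls exist by the Lindel\"of property. On $B(c_i,r_i)$ all $\chi_j$ with $j>i$ vanish, and
$1-\sum_{j\le i}\chi_j(x)=\prod_{j\le i}(1-\theta_j(\|x-c_j\|^2))=0$. The other claims are read off the formula.
\end{proof}

\section{Smooth Moreau envelopes}\label{s:env}

We begin with a convex approximation that carries no estimate on derivatives.

\begin{lem}\label{l:convex}
Let $\psi:H\to\R$ be convex with $L$-Lipschitz gradient, and let $\tau>0$. Then there is a convex $\Psi\in\FF(H)$ such that
$$\psi\le\Psi\le\psi+2\tau(1+\|\cdot\|).$$
\end{lem}

\begin{proof}
Take finite-dimensional subspaces $V_1\subset V_2\subset\cdots$ with dense union, and put
$$\rho_n(x)=\big(\|x-P_{V_n}x\|^2+n^{-2}\big)^{1/2}.$$
Each $\rho_n$ is convex and $1$-Lipschitz. Also $1/n\le\rho_n\le1+\|\cdot\|$, and $\rho_n\to0$ pointwise. Let $C_n\subset V_n$ be a finite $(1/n)$-net of the closed ball of radius $n$ in $V_n$. For $c\in C_n$ define
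$$h_{n,c}(x)=\psi(c)+\scal{\nabla\psi(c)}{x-c}+\tau\rho_n(x).$$
These functions are convex, belong to $\FF(H)$ and satisfy $h_{n,c}\le\psi+\tau\rho_n$.

If $n\ge\|x\|$, some $c\in C_n$ satisfies $\|x-c\|\le\rho_n(x)$, and then
$$h_{n,c}(x)\ge\psi(x)-\tfrac L2\rho_n(x)^2+\tau\rho_n(x).$$
Taking $n$ large, we see that
\begin{equation}\label{e:above}
\text{for every $x\in H$ there are $n$ and $c\in C_n$ with } h_{n,c}(x)>\psi(x).
\end{equation}

Fix a convex $\theta\in\CC^\infty(\R)$ with $\theta=0$ on $]-\infty,-1]$, $\theta'>0$ on $]-1,+\infty[$ and $\theta(0)=1$. On the open convex set $\Omega=\{(x,s):s>\psi(x)\}$ put
$$\Theta(x,s)=\sum_{n\ge1}\sum_{c\in C_n}\theta\Big(\frac n\tau\big(h_{n,c}(x)-s\big)\Big).$$
A term with index $n$ can be nonzero only if
\begin{equation}\label{e:active}
s-\psi(x)<\tau\rho_n(x)+\tau/n\le2\tau\rho_n(x).
\end{equation}
Let $(x_0,s_0)\in\Omega$ and $\gamma=s_0-\psi(x_0)$. On the neighborhood where $s-\psi(x)>\gamma/2$ and $\|x-x_0\|<\gamma/(8\tau)$, condition \eqref{e:active} fails as soon as $\rho_n(x_0)<\gamma/(8\tau)$. Hence the sum is locally finite on $\Omega$. It follows that $\Theta$ is smooth and convex, and that $\partial_s\Theta<0$ wherever $\Theta>0$.

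By \eqref{e:above}, $\Theta(x,s)>1$ when $s$ is slightly larger than $\psi(x)$. By \eqref{e:active}, $\Theta(x,s)=0$ when $s\ge\psi(x)+2\tau(1+\|x\|)$. So the equation $\Theta(x,s)=1$ has exactly one solution $s=\Psi(x)$, and it obeys the required bounds. The epigraph of $\Psi$ is $\{(x,s)\in\Omega:\Theta(x,s)\le1\}$, which is convex.

Finally, near $(x_0,\Psi(x_0))$ we have $\Theta(x,s)=G(\pi_V(x),s)$ for some finite-dimensional $V$ and smooth $G$, with $\partial_sG<0$ at $(\pi_V(x_0),\Psi(x_0))$. The finite-dimensional implicit function theorem and the uniqueness of the solution show that $\Psi$ is a smooth function of $\pi_V(x)$ near $x_0$.
\end{proof}

The envelope preserves this local structure.

\begin{lem}\label{l:env}
If $\Psi\in\FF(H)$ is convex, then $e_1\Psi\in\FF(H)$.
\end{lem}

\begin{proof}
Fix $x_0$ and let $w_0=\Prox_1\Psi(x_0)$. Near $w_0$ write
$$\Psi(w)=G(Pw,\|Qw\|^2),\qquad P=P_V,\quad Q=\Id-P,$$
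where $G=G(\xi,s)$ is smooth and $V$ has been enlarged to contain $x_0$ and $w_0$. Then $\nabla\Psi(w)=\nabla_\xi G+2G_sQw$. The Hessian of $\Psi$ at $w_0$ is $\nabla^2_\xi G(w_0,0)$ on $V$ and $2G_s(w_0,0)\Id$ on $V^\perp\ne\{0\}$. By convexity, both are positive semidefinite. Therefore the mapping
$$\Lambda(\xi,s)=\big(\xi+\nabla_\xi G(\xi,s),\ s(1+2G_s(\xi,s))^2\big)$$
has at $(w_0,0)$ a block triangular Jacobian, with invertible diagonal blocks $\Id+\nabla_\xi^2G$ and $(1+2G_s)^2$. So $\Lambda$ has a smooth local inverse.

For $x$ near $x_0$, the point $w=\Prox_1\Psi(x)$ is near $w_0$, and $x=w+\nabla\Psi(w)$. Applying $P$ and $Q$ to this equation gives
$$\Lambda(Pw,\|Qw\|^2)=(Px,\|Qx\|^2).$$
Consequently,
$$e_1\Psi(x)=\Psi(w)+\tfrac12\|\nabla\Psi(w)\|^2
=\big(G+\tfrac12\|\nabla_\xi G\|^2+2sG_s^2\big)\circ\Lambda^{-1}(Px,\|Qx\|^2),$$
which has the required form.
\end{proof}

\begin{thm}[smoothing with the same Lipschitz constant]\label{t:smooth}
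Let $v:H\to\R$ have an $L$-Lipschitz gradient, where $L>0$, and let $R,\eta>0$. Then there is $\tilde v\in\FF(H)$ such that
\begin{enumerate}[label=\rm(\alph*)]
\item\label{s:a} $\|\nabla^2\tilde v\|\le L$ on $H$;
\item\label{s:b} $|\tilde v-v|+\|\nabla\tilde v-\nabla v\|\le\eta$ on $B(0,R)$.
\end{enumerate}
\end{thm}

\begin{proof}
The function $F=(v+L\jj)/(2L)$ is convex with $1$-Lipschitz gradient. By Fact~\ref{f:moreau}, $F=e_1f$ for some $f\in\Gamma_0(H)$. For $\delta>0$, the function $\psi=e_\delta f$ is convex with Lipschitz gradient, and $e_1\psi=e_\delta F$. Bounding $F$ from below by its tangent at $x$ yields
$$F(x)-\tfrac\delta2\|\nabla F(x)\|^2\le e_1\psi(x)\le F(x).$$
Let $\Psi$ be given by Lemma~\ref{l:convex} and put $\Phi=e_1\Psi$. Testing the infimum at $\Prox_1\psi(x)$ gives
$$e_1\psi(x)\le\Phi(x)\le e_1\psi(x)+2\tau\big(1+\|\Prox_1\psi(x)\|\big).$$
Both $\nabla F$ and $\Prox_1\psi$ are bounded on bounded sets. Given $t\in\left]0,1\right[$, we can therefore choose $\delta$ and then $\tau$ so that $|\Phi-F|\le t^2$ on $B(0,R+1)$.

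By Lemma~\ref{l:env}, $\Phi\in\FF(H)$. By Fact~\ref{f:moreau}\ref{f:m1}, $0\le\nabla^2\Phi\le\Id$. Thus $\tilde v=2L\Phi-L\jj$ belongs to $\FF(H)$ and satisfies \ref{s:a}.

The function $d=\Phi-F$ has a $2$-Lipschitz gradient. For $x\in B(0,R)$ and $\|h\|=1$,
$$t\scal{\nabla d(x)}{h}\le d(x+th)-d(x)+t^2\le3t^2 .$$
Hence $\|\nabla d\|\le3t$ on $B(0,R)$. As $\tilde v-v=2Ld$, \ref{s:b} holds for small $t$.
\end{proof}

\section{Analytic approximation with control of the Hessian}\label{s:app}

In Theorem~\ref{t:smooth} the errors of order zero and one can be made arbitrarily small while the Hessian bound stays fixed. They can therefore absorb the derivatives of any partition of unity.

For $u\in\Cloc(U)$ and a continuous $S:U\to\Sym(H)$, define
$$\omega_{u,S}(x)=[u-\jj_{S(x)}](x).$$
If $u$ is $\CC^2$, this is $\|\nabla^2u(x)-S(x)\|$. In general
$$\omega_{u,S}(x)\le[u-\jj_{S(a)}](x)+\|S(x)-S(a)\|,$$
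so $\omega_{u,S}$ is upper semicontinuous.

\subsection{Smooth approximation}

\begin{prop}\label{p:glue}
Let $u\in\Cloc(U)$. Let $S:U\to\Sym(H)$ and $m,\varepsilon:U\to\RP$ be continuous, with $\omega_{u,S}<m$. Then there is $w\in\MM(U)$ such that
\begin{equation}\label{e:three}
|w-u|<\varepsilon,\qquad\|\nabla w-\nabla u\|<\varepsilon,\qquad\|\nabla^2w-S\|<m\qquad\text{on }U.
\end{equation}
\end{prop}

\begin{proof}
Near each point, some constant lies strictly between $\omega_{u,S}$ and $m$. A partition of unity gives a continuous $m'$ with $\omega_{u,S}<m'<m$. Decreasing $\varepsilon$, we may assume $\varepsilon\le m-m'$.

For $a\in U$ pick $L_a$ with $\omega_{u,S}(a)<L_a<m'(a)$. By Lemma~\ref{l:wells}\ref{w:b} and continuity, there are a ball $B_a\subseteq U$ centered at $a$ and a function $v_a$ with $L_a$-Lipschitz gradient on $H$ such that, on $B_a$,
$$u=\jj_{S(a)}+v_a,\qquad L_a+\|S-S(a)\|<m',\qquad\varepsilon>\varepsilon(a)/2 .$$
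Take the partition of Lemma~\ref{l:part} with $\supp\chi_j\subset B_{a_j}$, and let $K_j=1+\sup_H|\chi_j|_2$. Theorem~\ref{t:smooth} provides $\tilde v_j\in\FF(H)$ with $\|\nabla^2\tilde v_j\|\le L_{a_j}$, such that $d_j=\tilde v_j-v_{a_j}$ satisfies
$$|d_j|+\|\nabla d_j\|\le2^{-j-2}\varepsilon(a_j)/K_j\quad\text{on }B_{a_j}.$$
Each of the three quantities
\begin{equation}\label{e:errors}
|\chi_jd_j|,\qquad\|\nabla(\chi_jd_j)\|,\qquad2\|\nabla\chi_j\|\,\|\nabla d_j\|+\|\nabla^2\chi_j\|\,|d_j|
\end{equation}
is at most $2|\chi_j|_2(|d_j|+\|\nabla d_j\|)$. It is therefore less than $2^{-j}\varepsilon$ throughout $U$.

Put $w_j=\jj_{S(a_j)}+\tilde v_j$ and $w=\sum_j\chi_jw_j\in\MM(U)$. On $B_{a_j}$ we have $w_j=u+d_j$. Hence $w-u=\sum_j\chi_jd_j$, which gives the first two inequalities in \eqref{e:three}. Since $\sum_j\nabla\chi_j=0$ and $\sum_j\nabla^2\chi_j=0$,
$$\nabla^2w=\sum_j\chi_j\nabla^2w_j+\sum_j\big(\nabla\chi_j\otimes\nabla d_j+\nabla d_j\otimes\nabla\chi_j+d_j\nabla^2\chi_j\big).$$
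On $B_{a_j}$ we have $\|\nabla^2w_j-S\|\le L_{a_j}+\|S-S(a_j)\|<m'$. Together with the bound on \eqref{e:errors}, this gives $\|\nabla^2w-S\|<m'+\varepsilon\le m$.
\end{proof}

\subsection{From smooth to analytic}

\begin{lem}\label{l:analytic}
Let $w\in\MM(U)$ and let $\delta>0$ be a constant. Then there is an analytic $g:U\to\R$ with $|g-w|_2\le\delta$ on $U$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:part} to a cover by sets on which $w$ has a single representation. On $B(c_j,3r_j)$ we then have a finite sum
$$w=\sum_lT_{jl}\cdot(G^0_{jl}\circ\pi_j),\qquad\pi_j=\pi_{V_j},$$
and we may assume $c_1,\dots,c_j\in V_j$. For $i\le j$, the affine function
$$\ell_i(\xi,s)=s-2\scal{\xi}{c_i}+\|c_i\|^2$$
on $V_j\times\R$ satisfies $\ell_i(\pi_j(x))=\|x-c_i\|^2$. Its Lipschitz constant $(1+4\|c_i\|^2)^{1/2}$ does not depend on $j$.

Choose $\beta_j\in\CC_c^\infty(V_j\times\R)$ equal to $1$ on the bounded set $\pi_j(B(c_j,3r_j))$, and put
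$$G_{jl}=G^0_{jl}\,\beta_j\,(\theta_j\circ\ell_j)\prod_{i<j}(1-\theta_i\circ\ell_i),\qquad Z_j=\bigcup_l\supp G_{jl}.$$
Then $\chi_jw$, extended by zero, equals $\sum_lT_{jl}\cdot(G_{jl}\circ\pi_j)$ on $H$. The set $Z_j$ is compact and lies in $\{\ell_i\ge r_i^2\}$ for each $i<j$. Hence, for $x\in B(c_i,r_i)$ and all $j>i$,
\begin{equation}\label{e:dist}
\dist(\pi_j(x),Z_j)\ge d:=\frac{r_i^2-\|x-c_i\|^2}{(1+4\|c_i\|^2)^{1/2}}>0 .
\end{equation}

Identify $V_j\times\R$ isometrically with $\R^N$. For $G\in\CC_c^\infty(\R^N)$, consider the entire function
$$G^\sigma(\zeta)=(2\pi\sigma^2)^{-N/2}\int_{\R^N}G(y)\exp\Big(-\frac1{2\sigma^2}\sum_{k=1}^N(\zeta_k-y_k)^2\Big)\,dy .$$
As $\sigma\downarrow0$, $G^\sigma\to G$ in the Schwartz space. Moreover,
\begin{equation}\label{e:gauss}
|G^\sigma(\zeta)|\le\frac{\|G\|_{L^1}}{(2\pi\sigma^2)^{N/2}}
\exp\Big(-\frac{\dist(\operatorname{Re}\zeta,\supp G)^2-\|\operatorname{Im}\zeta\|^2}{2\sigma^2}\Big).
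\end{equation}
The polynomials $T_{jl}$ and $\pi_j$ extend to $H_{\mathbb C}$. Thus
$$g_j=\sum_lT_{jl}\cdot(G_{jl}^{\sigma_j}\circ\pi_j)$$
is holomorphic on $H_{\mathbb C}$ and real on $H$. We choose $\sigma_j$ so small that
\begin{enumerate}[label=\rm(\roman*)]
\item\label{g:1} $|g_j-\chi_jw|_2\le2^{-j}\delta$ on $H$;
\item\label{g:2} $|g_j(z)|\le2^{-j}$ for all $z\in H_{\mathbb C}$ with $\|z\|\le j$ and
$$\dist(\operatorname{Re}\pi_j(z),Z_j)^2-\|\operatorname{Im}\pi_j(z)\|^2\ge1/j .$$
\end{enumerate}
Condition \ref{g:1} can be met by the Schwartz convergence, because $T_{jl}$, $\pi_j$ and their derivatives grow polynomially in $\|x\|$, and $\|x\|^2\le\|\pi_j(x)\|$. Condition \ref{g:2} can be met by \eqref{e:gauss}.

By \ref{g:1}, the series $g=\sum_jg_j=w+\sum_j(g_j-\chi_jw)$ converges on $U$, and $|g-w|_2\le\delta$.

To prove analyticity, fix $x\in U$ and take $i$ and $d$ as in \eqref{e:dist}. For every $j$ and every $z\in H_{\mathbb C}$,
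$$\|\pi_j(z)-\pi_j(x)\|\le\|z-x\|\,\big(1+2\|x\|+\|z-x\|\big).$$
So there is a complex ball about $x$, independent of $j$, on which $\|\pi_j(z)-\pi_j(x)\|\le d/3$. On this ball, for $j>i$,
$$\dist(\operatorname{Re}\pi_j(z),Z_j)^2-\|\operatorname{Im}\pi_j(z)\|^2\ge(2d/3)^2-(d/3)^2=d^2/3 .$$
By \ref{g:2}, $|g_j|\le2^{-j}$ on the ball for all large $j$. The series converges uniformly there, so $g$ is analytic near $x$.
\end{proof}

We can now answer question \ref{q:A}.

\begin{thm}[Whitney approximation of order two]\label{t:C2}
Let $u\in\CC^2(U)$ and let $\varepsilon:U\to\RP$ be continuous. Then there is an analytic $g:U\to\R$ such that
$$|g-u|<\varepsilon,\qquad\|\nabla g-\nabla u\|<\varepsilon,\qquad\|\nabla^2g-\nabla^2u\|<\varepsilon\qquad\text{on }U.$$
\end{thm}

\begin{proof}
Proposition~\ref{p:glue}, applied to $v$ with $S=\nabla^2v$ and followed by Lemma~\ref{l:analytic}, shows that
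\begin{equation}\label{e:unif}
\text{for every $v\in\CC^2(U)$ there is an analytic $k$ with $|k-v|_2\le1$ on $U$.}
\end{equation}
Take a partition as in Lemma~\ref{l:part} such that $\varepsilon$ has a positive lower bound on each $\supp\chi_j$. For sufficiently small $t_j>0$, the smooth positive function $h_0=\sum_jt_j\chi_j$ satisfies $|h_0|_2\le\varepsilon/6$.

By \eqref{e:unif}, choose an analytic $k_1$ with $|k_1-\log h_0|_2\le1$. Then $h=\exp k_1$ is analytic and positive, and
$$|h|_2=|h_0\exp(k_1-\log h_0)|_2<3|h_0|_2\le\varepsilon/2 .$$
By \eqref{e:unif} again, choose an analytic $k_2$ with $|k_2-u/h|_2\le1$. The function $g=hk_2$ is analytic, and
$$|g-u|_2\le|h|_2\,|k_2-u/h|_2<\varepsilon/2 .\qedhere$$
\end{proof}

\begin{thm}[analytic approximation with prescribed Hessian bounds]\label{t:main}
Let $u\in\Cloc(U)$. Let $S:U\to\Sym(H)$ and $m,\varepsilon:U\to\RP$ be continuous, with $\omega_{u,S}<m$. Then there is an analytic $g:U\to\R$ such that
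$$|g-u|<\varepsilon,\qquad\|\nabla g-\nabla u\|<\varepsilon,\qquad\|\nabla^2g-S\|<m\qquad\text{on }U.$$
In particular, if $\nabla u$ is $L$-Lipschitz, one can have $\|\nabla^2g\|<L+\varepsilon$.
\end{thm}

\begin{proof}
Take $w$ from Proposition~\ref{p:glue}. Apply Theorem~\ref{t:C2} to $w$ with the continuous positive tolerance
$$\min\big\{\varepsilon-|w-u|,\ \varepsilon-\|\nabla w-\nabla u\|,\ m-\|\nabla^2w-S\|\big\}.$$
For the last assertion take $S=0$ and $m=L+\varepsilon$.
\end{proof}

\section{The extension theorem of order two}\label{s:ext}

\begin{df}
Let $E\subseteq H$ be closed and nonempty. A Whitney field of order $k$ on $E$ is a family $(T_x)_{x\in E}$ of continuous polynomials of degree at most $k$ with the following property. For every $a\in E$ and $\delta>0$ there is $r>0$ such that
\begin{equation}\label{e:W}
\|\nabla^i(T_x-T_y)(y)\|\le\delta\|x-y\|^{k-i}\qquad(0\le i\le k)
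\end{equation}
for all distinct $x,y\in E\cap B(a,r)$.
\end{df}

By Taylor's formula, the Taylor polynomials of a $\CC^k$ function form a Whitney field. To prove the converse for $k=2$, we first find an extension that has the right second-order behavior at the points of $E$.

\begin{lem}\label{l:strict}
Let $(T_x)_{x\in E}$ be a Whitney field of order two. Then there is $u\in\Cloc(H)$ such that, for every $x\in E$,
\begin{equation}\label{e:jet}
u(x)=T_x(x),\qquad\nabla u(x)=\nabla T_x(x),
\end{equation}
and $[u-T_x](x)=0$.
\end{lem}

\begin{proof}
\emph{Step 1: for each $\delta>0$ there is $u\in\Cloc(H)$ that satisfies \eqref{e:jet} and $[u-T_x](x)\le11\delta$ for all $x\in E$.}

For $a\in E$, let $B_a=B(a,r)$ be as in \eqref{e:W}. On $E\cap B_a$ put
$$v(y)=(T_y-T_a)(y),\qquad p(y)=\nabla(T_y-T_a)(y).$$
Fix $x,y\in E\cap B_a$. The polynomial $R=T_x-T_a$ satisfies $\|\nabla^2R\|\le\delta$, $R(x)=v(x)$ and $\nabla R(x)=p(x)$. By \eqref{e:W},
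$$|v(y)-R(y)|\le\delta\|x-y\|^2,\qquad\|p(y)-\nabla R(y)\|\le\delta\|x-y\| .$$
Hence \eqref{e:M} holds with $M=2\delta$. By Lemma~\ref{l:wells}\ref{w:a}, $(v,p)$ extends to a function $v_a$ with $10\delta$-Lipschitz gradient. The function $u_a=T_a+v_a$ satisfies \eqref{e:jet} and $[u_a-T_x](x)\le11\delta$ for all $x\in E\cap B_a$.

Take a partition of unity $(\chi_j)$ on $H$ subordinate to the balls $B_a$ and the set $H\setminus E$. If $\supp\chi_j$ meets $E$, choose $a$ with $\supp\chi_j\subset B_a$ and let $u^j=u_a$. Otherwise let $u^j=0$. Put $u=\sum_j\chi_ju^j$.

For $x\in E$ we have $u-T_x=\sum_j\chi_j(u^j-T_x)$. Whenever $x\in\supp\chi_j$, the function $u^j-T_x$ and its gradient vanish at $x$. So \eqref{e:jet} holds, and \eqref{e:prod} gives $[u-T_x](x)\le11\delta$.

\emph{Step 2: passage to the limit.} By Step 1, choose $u_n\in\Cloc(H)$ satisfying \eqref{e:jet} and $[u_n-T_x](x)<2^{-n}$ for all $x\in E$. On $E$, the difference $u_{n+1}-u_n$ vanishes with its gradient, and $[u_{n+1}-u_n]<2^{1-n}$. By Lemma~\ref{l:wells}\ref{w:c}, it agrees near $E$ with a function $w_n$ whose gradient is $10\cdot2^{-n}$-Lipschitz on $H$.

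All $w_n$ and $\nabla w_n$ vanish at any fixed point of $E$. Hence $\sum_nw_n$ and $\sum_n\nabla w_n$ converge uniformly on bounded sets. The function $u=u_1+\sum_nw_n$ belongs to $\Cloc(H)$ and satisfies \eqref{e:jet}. For each $N$ we have $u=u_N+\sum_{n\ge N}w_n$ on a neighborhood of $E$, so
$$[u-T_x](x)\le2^{-N}+10\sum_{n\ge N}2^{-n}\qquad(x\in E).$$
Let $N\to\infty$.
\end{proof}

\begin{thm}[Whitney extension of order two]\label{t:ext}
Let $E\subseteq H$ be closed and nonempty, and let $(T_x)_{x\in E}$ be continuous polynomials of degree at most two. The following are equivalent:
\begin{enumerate}[label=\rm(\alph*)]
\item\label{x:a} $(T_x)_{x\in E}$ is a Whitney field of order two;
\item\label{x:b} some $F\in\CC^2(H)$ has second-order Taylor polynomial $T_x$ at every $x\in E$;
\item\label{x:c} there is such an $F$ that is, in addition, analytic on $H\setminus E$.
\end{enumerate}
\end{thm}

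\begin{proof}
\ref{x:c}$\Rightarrow$\ref{x:b} is trivial, and \ref{x:b}$\Rightarrow$\ref{x:a} is Taylor's formula.

\noindent\ref{x:a}$\Rightarrow$\ref{x:c}: Let $u$ be given by Lemma~\ref{l:strict}. By \eqref{e:W}, the mapping $x\mapsto\nabla^2T_x$ is continuous on $E$. Dugundji's theorem \cite{Du} states that a continuous mapping from a closed subset of a metric space into a normed space has a continuous extension. Let $S:H\to\Sym(H)$ be such an extension. The function $\omega=\omega_{u,S}$ is upper semicontinuous on $H$ and vanishes on $E$.

Let $U=H\setminus E$ and $d=\dist(\cdot,E)$. If $U$ is empty, the next paragraph is not needed.

For $b\in U$, choose a ball $B_b\subseteq B(b,d(b)/2)$ about $b$ on which $\omega<\omega(b)+d(b)$. Take a partition of unity on $U$ with $\supp\chi_j\subset B_{b_j}$, and put
$$m=\sum_j\big(\omega(b_j)+d(b_j)\big)\chi_j .$$
Then $m$ is continuous and $m>\omega$ on $U$. If $\chi_j(x)>0$, then $\|x-b_j\|\le d(b_j)/2\le d(x)$, so $\|b_j-a\|\le2\|x-a\|$ for every $a\in E$. Upper semicontinuity of $\omega$ at $a$ now gives
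\begin{equation}\label{e:m0}
m(x)\to0\quad\text{as }x\to a\in E,\ x\in U .
\end{equation}
Theorem~\ref{t:main} with $\varepsilon=d^2$ provides an analytic function $g$ on $U$.

Define $F=g$ on $U$ and $F=u$ on $E$. Let $a\in E$. Since $|F(x)-u(x)|\le\|x-a\|^2$ for all $x$, the function $F$ is differentiable at $a$, with $\nabla F(a)=\nabla u(a)$. This holds at every point of $E$, so
$$\|\nabla F(x)-\nabla u(x)\|\le\|x-a\|^2\qquad(x\in H).$$
By Lemma~\ref{l:strict}, $\nabla u(x)=\nabla T_a(x)+o(\|x-a\|)$. Hence $\nabla F$ is differentiable at $a$ with derivative $S(a)$, and $T_a$ is the Taylor polynomial of $F$ at $a$.

Finally, $\nabla^2F-S$ vanishes on $E$. On $U$ it is continuous and has norm less than $m$. By \eqref{e:m0}, it is continuous on $H$, so $F\in\CC^2(H)$.
\end{proof}

\section{Proximal mappings and the proximal average}\label{s:prox}

In $\R^n$, the convexity condition in the next result characterizes the functions whose proximal mapping is $\kappa$-Lipschitz \cite[Section 4]{CWP}. For $\kappa=1$ it says that $f$ is convex.

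\begin{cor}[density of analytic proximal mappings]
Let $\mu,\kappa,\varepsilon>0$, and suppose that $f+\frac{\kappa-1}{\mu\kappa}\jj\in\Gamma_0(H)$. Then there is an analytic $\tilde f:H\to\R$ with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{c:a} The function $\tilde f+\frac{\kappa-1}{\mu\kappa}\jj$ is convex, and $\Prox_\mu\tilde f$ is a $\kappa$-Lipschitz analytic diffeomorphism of $H$.
\item\label{c:b} $\|\Prox_\mu\tilde f(x)-\Prox_\mu f(x)\|\le\varepsilon(1+\|x\|)$ for all $x\in H$.
\item\label{c:c} If $\Prox_\mu f$ is $\CC^1$, then the derivatives of the two proximal mappings differ by at most $\varepsilon$ on $H$.
\end{enumerate}
\end{cor}

\begin{proof}
By Fact~\ref{f:moreau}\ref{f:m2}, the convex function $F=(\mu f+\jj)^*$ has a $\kappa$-Lipschitz gradient, and $\nabla F-\frac\kappa2\Id$ is $\frac\kappa2$-Lipschitz. Also $\Prox_\mu f=\nabla F$.

Let $\delta>0$. Theorem~\ref{t:main}, with $S=\frac\kappa2\Id$ and $m=\frac\kappa2+\delta$, gives an analytic $g$ such that
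$$\|\nabla g-\nabla F\|<\delta,\qquad-\delta\Id\le\nabla^2g\le(\kappa+\delta)\Id .$$
If $F$ is $\CC^2$, we use Theorem~\ref{t:C2} instead, and obtain in addition $\|\nabla^2g-\nabla^2F\|<\delta$. Put
$$\tilde F=\frac{\kappa}{\kappa+3\delta}(g+2\delta\jj),\qquad\tilde f=\frac{\tilde F^*-\jj}{\mu}.$$
Then $\frac{\kappa\delta}{\kappa+3\delta}\Id\le\nabla^2\tilde F\le\kappa\Id$. So $\Prox_\mu\tilde f=\nabla\tilde F$ is a $\kappa$-Lipschitz bijection. Its inverse $\nabla\tilde F^*$ is analytic by the inverse function theorem, and hence so is $\tilde f$. Fact~\ref{f:moreau}\ref{f:m2} gives the convexity in \ref{c:a}. Finally,
$$(\kappa+3\delta)(\tilde F-F)=\kappa(g-F)+2\kappa\delta\jj-3\delta F .$$
Differentiating once and twice yields \ref{c:b} and \ref{c:c} for small $\delta$.
\end{proof}

\begin{cor}[analytic regularization of the proximal average]
Let $\mu>0$ and $\alpha\in\left]0,1\right[$, and let $f,g:H\to\RX$ be proper with $e_\mu f$ and $e_\mu g$ finite. Suppose that $g$ has an $L$-Lipschitz gradient on $H$ and that $g+\mu^{-1}\jj$ is convex. Then for every continuous $\varepsilon:H\to\RP$ there is an analytic $h$ such that $|h-\vphi|<\varepsilon$, $\|\nabla h-\nabla\vphi\|<\varepsilon$ and
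$$-\Big(\frac1\mu+\varepsilon\Big)\Id\le\nabla^2h\le\Big(\frac{L+\alpha/\mu}{1-\alpha}+\varepsilon\Big)\Id .$$
\end{cor}

\begin{proof}
As in \cite[Sections 5 and 8]{CWP}, the identity $e_\mu f=\mu^{-1}\jj-(f+\mu^{-1}\jj)^*(\cdot/\mu)$ gives
$$\vphi+\mu^{-1}\jj=\big(\alpha(f+\mu^{-1}\jj)^*+(1-\alpha)(g+\mu^{-1}\jj)^*\big)^* .$$
By two applications of Fact~\ref{f:moreau}\ref{f:m2}, this convex function has a $K$-Lipschitz gradient, where $K=(L+1/\mu)/(1-\alpha)$. Apply Theorem~\ref{t:main} to $\vphi$ with $S=(K/2-1/\mu)\Id$ and $m=K/2+\varepsilon$.
\end{proof}

\begin{rem}
Lasry and Lions \cite{LL} showed that every bounded, uniformly continuous function on $H$ is a uniform limit of functions with bounded Lipschitz gradient. By Theorem~\ref{t:main}, it is also a uniform limit of analytic functions with bounded first and second derivatives.
\end{rem}

\section{Beyond order two}\label{s:high}

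Theorems~\ref{t:main} and~\ref{t:ext} both meet an obstruction at order three. The obstruction is due to Wells \cite{We}; see also \cite{NS}. We include the short argument for completeness.

\begin{ex}\label{ex:wells}
In $\ell^2$, with coordinatewise order, let
$$A_-=\{x\le0:\|x\|\le1\},\qquad A_+=\{x\ge0:\|x\|=1\}.$$
If $g$ is $\CC^2$ near the closed unit ball and $\sup_{A_-}g<\inf_{A_+}g$, then $\nabla^2g$ is not Lipschitz on that ball.
\end{ex}

\begin{proof}
Otherwise there is $M$ such that $\|\nabla g\|\le M$ and $\nabla^2g$ is $M$-Lipschitz on the ball. Let $\gamma=\inf_{A_+}g-\sup_{A_-}g$ and $N>n$. Restrict $g$ to $\R^N$ and average it over all permutations of the coordinates. The resulting symmetric function $\bar g$ has the same bounds and a gap of at least $\gamma$.

Let $t=n^{-1/2}$. For $0\le j\le n$, let $y_j$ have its first $j$ coordinates equal to $t$, the next $n-j$ equal to $-t$, and the rest zero. Then $y_0\in A_-$ and $y_n\in A_+$. At the midpoint $z_j$ of $y_{j-1}$ and $y_j$, the $j$th coordinate vanishes, as do the last $N-n$. By symmetry, $|\partial_j\bar g(z_j)|\le M/\sqrt{N-n}$. Taylor's formula at each $z_j$ gives
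$$\gamma\le\sum_{j=1}^n\big(\bar g(y_j)-\bar g(y_{j-1})\big)\le n\Big(\frac{2tM}{\sqrt{N-n}}+\frac{Mt^3}3\Big).$$
Letting $N\to\infty$ and then $n\to\infty$, we obtain $\gamma\le0$, a contradiction.
\end{proof}

The Moreau envelope $\frac12\sum_i\max\{x_i,0\}^2$ equals $0$ on $A_-$ and $\frac12$ on $A_+$. So the approximants in Theorem~\ref{t:main} cannot in general have bounded third derivatives.

The same example rules out extension at higher orders. Let $r_j=4^{-j}$, fix a unit vector $c$, and put
$$E=\{0\}\cup\bigcup_{j\ge1}r_j\big(4c+(A_-\cup A_+)\big).$$
Let $T_x$ be the constant $r_j^j$ for $x\in r_j(4c+A_+)$, and zero for all other $x\in E$. The set $r_j(4c+A_+)$ is at distance at least $r_j$ from the rest of $E$, so this is a Whitney field of every order. A $\CC^3$ extension would have a Lipschitz Hessian near $0$, which after rescaling contradicts Example~\ref{ex:wells}. Thus Theorem~\ref{t:ext}, with the known cases $k\le1$, completes the picture: \emph{Whitney's extension theorem of order $k$ holds in $\ell^2$ if and only if $k\le2$.}

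For approximation, our method does not reach beyond order two. It relies on the fact that a bound on the Hessian is a convexity condition, and we know of no substitute at higher orders. Theorem~\ref{t:C2} extends coordinatewise to mappings into $\R^m$, but we have not treated infinite-dimensional ranges or nonseparable domains. The main question we leave open is the following.

\emph{For $k\ge3$, can every $\CC^k$ function on $\ell^2$ be approximated by $\CC^\infty$ functions, together with its first $k$ derivatives?}

\end{document}
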